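# The Iwatsuka conjecture: counterexamples and a classification of flat bands

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Iwatsuka conjecture states that a non-constant planar magnetic field depending on one variable gives a Schrödinger operator with purely absolutely continuous spectrum. We disprove it with a positive, periodic, real-analytic field. We then find all counterexamples among locally integrable fields that have a fixed sign near each end of the line. The $n$-th band is flat exactly when the field is generated by a Toda chain with $n$ degrees of freedom. As a consequence, the conjecture holds for every field in this class that is not real analytic, is unbounded, or has a limit at one end. We also treat electric potentials, and we construct a sign-changing periodic field whose lowest band is flat.

## 1. Introduction

Let $b\in L^1_{\rm loc}(\mathbb R)$ and $V\in L^\infty(\mathbb R)$ be real, and let $a$ be a primitive of $b$. Functions that agree almost everywhere are identified. On $L^2(\mathbb R^2)$ consider
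$$H(b,V)=-\partial_x^2+(-i\partial_y-a(x))^2+V(x),\qquad H(b)=H(b,0).$$
A Fourier transform in $y$ turns $H(b,V)$ into the direct integral over $k\in\mathbb R$ of
$$h(k)=-\partial_x^2+(k-a(x))^2+V(x).$$
If $|a|\to\infty$ at both ends, then $h(k)$ has eigenvalues $\lambda_0(k)<\lambda_1(k)<\cdots$. The $n$-th band is *flat* if $\lambda_n$ is constant.

Măntoiu, Purice and Richard [MPR] express the essential spectrum of an anisotropic magnetic Hamiltonian through asymptotic operators. They also prove non-propagation at energies outside the spectra of these operators. Propagation at energies inside those spectra depends on the spectral type, which their method does not determine. In their Cartesian example [MPR, §5.4], with the usual kinetic energy, the asymptotic operators are of the form $H(b,V)$. The basic question about these operators goes back to Iwatsuka [I] and to Cycon, Froese, Kirsch and Simon [CFKS, §6.5].

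**Conjecture.** *If $b$ is not constant, then $H(b)$ has purely absolutely continuous spectrum.*

The original setting is that of smooth fields with $0<\inf b\le\sup b<\infty$.

### Previous results

Iwatsuka [I] proved the conjecture in that setting when $\limsup_{-\infty}b<\liminf_{+\infty}b$ (or the reverse), and for certain fields that are constant outside a compact set. Further sufficient conditions are in [MP, EK, T, EKT], and random fields are treated in [LWW].

Raymond and Royer [RR] excluded eigenvalues for fields with power-law behaviour at infinity. For positive integrable fields, such as a Gaussian, they excluded eigenvalues in part of the spectrum and left the rest open.

Most recently, Maichine [M] treated $b=b_\infty+q$ where $q$ has compact support and a fixed sign near one edge of its support. He records that the conjecture is open, even for $q\in C_0(\mathbb R)$.

Flat bands were known to occur with a *non-constant electric potential*. They occur for the Pauli operator $V=-b$ [DN], in the Laplace chains of Novikov and Veselov [NV], and for certain periodic potentials in a constant field, by work of Danilov [D].

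### Results

**Theorem 1 (counterexample).** *Let $u''=6-3e^u$ with $u(0)=\log\frac52$ and $u'(0)=0$. Then $b=3-e^u$ is real analytic, periodic and non-constant, and $\frac12\le b<3$. The number $3$ is an eigenvalue of $H(b)$ of infinite multiplicity.*

For $E>0$ and $n\ge1$, consider the system
$$u_1''=2E-3e^{u_1}+e^{u_2},\qquad u_j''=e^{u_{j-1}}-2e^{u_j}+e^{u_{j+1}}\quad(2\le j\le n),\tag{1}$$
where $e^{u_{n+1}}$ is read as $0$. Let $\mathcal T_n(E)$ be the set of fields $b=E-e^{u_1}$ obtained from real solutions of (1). Let $\mathcal T_0(E)$ consist of the constant field $E$.

**Theorem 2 (classification).**

(a) *The Cauchy data of (1) parametrize $\mathcal T_n(E)$ bijectively by $\mathbb R^{2n}$. Every $b\in\mathcal T_n(E)$ is bounded and real analytic, satisfies $a(x)=\frac{E}{2n+1}x+O(1)$, and has $\lambda_n\equiv E$. Exactly one member of $\mathcal T_n(E)$ is constant. For $n\geq1$, that member is a uniform limit of non-constant periodic members.*

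(b) *Let $b\in L^1_{\rm loc}(\mathbb R)$, and suppose that for some $R$ it does not change sign on $(R,\infty)$ and does not change sign on $(-\infty,-R)$. Then $H(b)$ has no singular continuous spectrum. A number $E$ is an eigenvalue if and only if $E>0$ and $b$ or $-b$ belongs to $\mathcal T_n(E)$ for some $n\ge0$.*

In (b) the field may vanish, and its signs at the two ends may differ.

**Corollary 3 (where the conjecture holds).** *Let $b$ be non-constant and as in Theorem 2(b). Then $H(b)$ has non-empty absolutely continuous spectrum. The spectrum is purely absolutely continuous in each of the following cases:*

1. *$b$ is not real analytic;*
2. *$b$ is unbounded;*
3. *some sequence of translates of $b$ converges to a constant in $L^1(I)$, for some non-empty bounded open interval $I$.*

Case 3 applies if $b$ has a finite limit at one end, is constant on an interval, or has vanishing oscillation in the sense of [MPR]. This settles the open cases of [M] and [RR] described above.

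The classification comes from a criterion that allows an electric potential and arbitrary sign changes. Assume
$$a(x)\to\pm\infty\quad\text{as }x\to\pm\infty.\tag{C}$$
Call $x_0$ a *separating point* if $a(s)\le a(x_0)\le a(t)$ whenever $s\le x_0\le t$.

**Theorem 4.** *Assume (C), and let $E\in\mathbb R$.*

(a) *$E$ is an eigenvalue of $H(b,V)$ if and only if there is a monic polynomial $P(x,k)=k^N+p_1(x)k^{N-1}+\dots+p_N(x)$, with $N\ge0$ and real $p_j\in W^{2,1}_{\rm loc}$, such that*
$$P''+2(k-a)P'+(E-V-b)P=0\qquad\text{for all }k.\tag{2}$$
*Here and below, primes denote $x$-derivatives.*

(b) *Suppose there are real $u_1,\dots,u_n\in W^{2,1}_{\rm loc}$ such that, with $F_j=e^{u_j}$ and $F_{n+1}=0$,*
$$F_1=E-V-b,\qquad u_1''=2b-F_1+F_2,\qquad u_j''=F_{j-1}-2F_j+F_{j+1}\quad(2\le j\le n).\tag{3}$$
*For $n=0$ this means $b+V=E$. Then $\lambda_n\equiv E$. Conversely, if $\lambda_n\equiv E$ and a separating point exists, then (3) has a solution.*

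**Corollary 5.**

(a) *If $|a|\to\infty$ at both ends and $b$ is not real analytic, then $H(b)$ is purely absolutely continuous.*

(b) *Let $b\equiv B>0$ and $n\ge1$. Then $\lambda_n\equiv E$ if and only if $V=E-B-e^{u_1}$, where $u$ solves (1) with its first equation replaced by $u_1''=2B-e^{u_1}+e^{u_2}$. If $V$ is non-constant, and either is not real analytic or has a limit at one end, then $H(B,V)$ is purely absolutely continuous.*

The sign hypothesis in Theorem 2(b) cannot be dropped.

**Theorem 6.** *There is a sign-changing, periodic, real-analytic field $b$ with mean $\bar b>0$ such that $\lambda_0\equiv5\bar b$ for $V=0$. Thus $\inf\sigma(H(b))$ is an eigenvalue of infinite multiplicity.*

### Method and credit

The link between Laplace transformations and Toda chains is classical, and [NV] uses it to produce degenerate levels. The first half of Theorem 4(b) is a one-variable form of that mechanism. The new points are that the chain can be closed up with $V=0$, and that every flat band must arise in the way Theorem 4 describes.

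For the converse we make $k$ complex, following an idea of Thomas [Th]. On a flat band the two Weyl functions coincide. Each can be controlled in one half of the $k$-plane, and together these bounds force the common function to be rational. A separating point makes it a Herglotz function. The correspondence between such functions and Jacobi matrices, used by Moser [Mo] for the Toda lattice, then gives (3).

## 2. Preliminaries and the counterexample

Let $\mathcal Q=\{\psi\in H^1(\mathbb R):a\psi\in L^2\}$, with its natural norm. For $k\in\mathbb C$ we define $h(k)$ by its form on $\mathcal Q$. We use two standard facts; see [K, Ch. VII] and [RS, §XIII.16] for the first.

* If $|a|\to\infty$ at both ends, the eigenvalues $\lambda_n(k)$ are simple and real analytic in $k\in\mathbb R$, and the $n$-th eigenfunction has exactly $n$ zeros. The operator $H(b,V)$ is unitarily equivalent to the direct sum of the operators of multiplication by $\lambda_n$. Hence it has no singular continuous spectrum. Its eigenvalues are the values of the flat bands, and they have infinite multiplicity.
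* (Analytic Fredholm theorem.) An analytic family of Fredholm operators of index zero on a connected open subset of $\mathbb C$ is either nowhere invertible, or invertible off a discrete set with meromorphic inverse.

If $a$ has the same infinite limit at both ends, then $\lambda_0(k)\ge\inf_x(k-a)^2-\|V\|_\infty$ is unbounded, so no band is flat. Also, $y\mapsto-y$ intertwines $H(b,V)$ and $H(-b,V)$. The case $|a|\to\infty$ therefore reduces to (C).

Fix $E\in\mathbb R$ and consider
$$\psi''=q_k\psi,\qquad q_k=(k-a)^2+V-E.\tag{4}$$
A solution *decays* at an end if $\psi$, $\psi'$ and $a\psi$ are square integrable there. The eigenfunctions of $h(k)$ with eigenvalue $E$ are the non-zero solutions decaying at both ends. Two solutions decaying at the same end are linearly dependent, because their Wronskian is constant and integrable. For solutions decaying at $+\infty$ and at $-\infty$, respectively, integration by parts gives
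$$-\psi'(x)\overline{\psi(x)}=\int_x^\infty\big(|\psi'|^2+q_k|\psi|^2\big),\qquad \psi'(x)\overline{\psi(x)}=\int_{-\infty}^x\big(|\psi'|^2+q_k|\psi|^2\big).\tag{5}$$

Given a base point $x_0$, put
$$\phi(x,k)=\int_{x_0}^x(k-a(t))\,dt.$$
Since $\phi'=k-a$ and $\phi''=-b$, the function $\psi=Pe^\phi$ solves (4) if and only if $P$ solves (2).

**Proof of Theorem 1.** The equation for $u$ describes motion in the strictly convex confining potential $3e^u-6u$, whose minimum is at $\log2$. So $u$ is analytic, periodic and non-constant, with maximum $\log\frac52$. This gives the stated properties of $b$.

Put $P=k-a+\frac12u'$. Then $P'=-b+\frac12u''=-\frac12e^u$, and
$$P''+2(k-a)P'+(3-b)P=e^u\big(-\tfrac12u'-(k-a)+P\big)=0.$$
Thus $Pe^\phi$ is a non-zero solution of (4) with $E=3$ and $V=0$. It has Gaussian decay because $b\ge\frac12$. Hence $3$ is an eigenvalue of $h(k)$ for every real $k$. ∎

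## 3. Proof of Theorem 4(a)

Assume (C) throughout this section. The reflection
$$x\mapsto-x,\qquad k\mapsto-k,\qquad a(x)\mapsto-a(-x),\qquad V(x)\mapsto V(-x)$$
preserves (C) and (4), and exchanges the two ends.

### Sufficiency

**Lemma 7.** *If a real polynomial $P$ in $k$ solves (2), then $\psi(\cdot,k)=Pe^\phi$ decays at both ends for every real $k$.*

*Proof.* Take $x_0=0$ and let $N=\deg P$. Fix $k_0\in\mathbb R$, and put $k_j=k_0+j$ for $1\le j\le N+1$. Lagrange interpolation gives constants $c_j$ such that
$$\psi(x,k_0)=\sum_{j=1}^{N+1}c_je^{-jx}\psi(x,k_j).$$
Choose $R$ so that $1\le q_{k_j}\le q_{k_0}$ on $[R,\infty)$ for all $j$. Let $f$ solve $f''=q_{k_0}f$ with $f(R)=f'(R)=1$. Comparing Volterra iterates gives $|\psi(x,k_j)|\le Cf(x)$ on $[R,\infty)$. Therefore $\psi=\psi(\cdot,k_0)$ satisfies $\psi/f\to0$ at $+\infty$.

Suppose $\psi\psi'>0$ at some point of $[R,\infty)$. For a suitable sign and small $\varepsilon>0$, the solution $\pm\psi-\varepsilon f$ has positive Cauchy data there, so it stays positive. This contradicts $\psi/f\to0$. Hence $\psi\psi'\le0$ on $[R,\infty)$, and
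$$\int_R^x(\psi'^2+q_{k_0}\psi^2)=[\psi\psi']_R^x\le-\psi(R)\psi'(R).$$
So $\psi$ decays at $+\infty$. Reflection gives decay at $-\infty$. ∎

If $P$ is monic, then $\psi(0,k)\neq0$ for all but finitely many $k$. So $E$ is an eigenvalue of $h(k)$ for all these real $k$, and hence an eigenvalue of $H(b,V)$.

### An estimate in a closed half-plane

**Lemma 8.** *Fix $x_0,x\in\mathbb R$. Let $|k|\to\infty$ with $\operatorname{Re}k\le0$, and let $\psi$ be any non-zero solution of (4) decaying at $+\infty$. Then $\psi(x_0)\ne0$ for large $|k|$, and, uniformly in the half-plane,*
$$\frac{\psi'(x_0)}{k\,\psi(x_0)}\to1,\qquad \frac{\psi(x)}{\psi(x_0)}e^{-\phi(x,k)}\to1.\tag{6}$$
*The same holds for $\operatorname{Re}k\ge0$ and solutions decaying at $-\infty$.*

*Proof.* By reflection it suffices to prove the first statement. Let $0<\varepsilon<\frac12$. Choose $R>\max(x,x_0)$ such that $a\ge0$ and $a^2+V-E\ge0$ on $[R,\infty)$, and such that
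$$2\exp\Big(-2\int_t^Ra\Big)<\varepsilon\qquad\text{for }t\in\{x,x_0\}.$$

Put $\sigma=-\operatorname{Re}k\ge0$. On $[R,\infty)$,
$$\operatorname{Re}(-\bar kq_k)=|k|^2(\sigma+2a)+\sigma(a^2+V-E)\ge0.$$
Multiplying the first identity in (5) by $-\bar k$ gives $\operatorname{Re}\big(\psi'(R)\overline{k\psi(R)}\big)\ge0$. So at the point $R$, both $|\psi'-k\psi|$ and $|k\psi|$ are at most $|\psi'+k\psi|$. Write $g=k-a$. For $|k|>3|a(R)|$ it follows that
$$|\psi'-g\psi|\le2|\psi'+g\psi|\ne0\qquad\text{at }R.$$

Define
$$\theta(t)=\int_R^tg,\qquad X=(\psi'+g\psi)e^{-\theta},\qquad Y=(\psi'-g\psi)e^{-\theta}.$$
Normalize $\psi$ so that $X(R)=1$; then $|Y(R)|\le2$. On $K=[\min(x,x_0),R]$ and for large $|k|$, equation (4) becomes
$$X'=(V-E-b)\frac{X-Y}{2g},\qquad Y'=-2gY+(V-E+b)\frac{X-Y}{2g}.$$
In integral form,
$$X(t)=1-\int_t^R(V-E-b)\frac{X-Y}{2g}\,ds,$$
$$Y(t)=e^{2\int_t^Rg}\,Y(R)-\int_t^Re^{2\int_t^sg}(V-E+b)\frac{X-Y}{2g}\,ds.$$

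For $t\le s$ in $K$ we have $|e^{2\int_t^sg}|\le e^{-2\int_t^sa}$, which is bounded independently of $k$. Since $b\in L^1(K)$, the integral operators have norm $O(|k|^{-1})$ on $C(K)$. Hence, for $t\in\{x,x_0\}$,
$$X(t)=1+O(|k|^{-1}),\qquad |Y(t)|\le\varepsilon+O(|k|^{-1}).$$
The two quotients in (6) equal
$$\frac{g(x_0)}k\cdot\frac{X+Y}{X-Y}(x_0)\qquad\text{and}\qquad\frac{g(x_0)}{g(x)}\cdot\frac{(X-Y)(x)}{(X-Y)(x_0)}.$$
Letting $|k|\to\infty$ and then $\varepsilon\to0$ proves (6). ∎

### Necessity

Suppose $\lambda_n\equiv E$, and fix any $x_0\in\mathbb R$.

*Step 1: the Weyl functions are meromorphic.* Let $\mathcal Q_+$ be the analogue of $\mathcal Q$ on $(x_0,\infty)$ with a Dirichlet condition at $x_0$. Let
$$T_+(k)=-\partial_x^2+q_k:\mathcal Q_+\to\mathcal Q_+^*.$$
This operator differs from the isomorphism $-\partial_x^2+a^2+1$ by an operator that is bounded from $\mathcal Q_+$ to $L^2$. The embedding $L^2\subset\mathcal Q_+^*$ is compact, so $T_+(k)$ is Fredholm of index zero. It is invertible for real $k\ll0$, because $a$ is bounded below on $(x_0,\infty)$. Thus $T_+(k)^{-1}$ is meromorphic on $\mathbb C$.

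Take a real $\chi\in C_c^\infty(\mathbb R)$ with $\chi(x_0)=1$. Then
$$\psi_+=\chi-T_+(k)^{-1}(-\chi''+q_k\chi)$$
solves (4) on $(x_0,\infty)$, decays at $+\infty$, and equals $1$ at $x_0$. The function
$$m_+(k)=\psi_+'(x_0)=-\int_{x_0}^\infty(\psi_+'\chi'+q_k\psi_+\chi)$$
is meromorphic, and real for real $k$. Define $T_-$, $\psi_-$ and $m_-=\psi_-'(x_0)$ in the same way on $(-\infty,x_0)$. Let $D\subset\mathbb C$ be the discrete set where $T_+$ or $T_-$ is not invertible.

*Step 2: they coincide and are rational.* For $k\in\mathbb R\setminus D$, the eigenfunction of $h(k)$ with eigenvalue $E$ is a non-zero multiple of $\psi_+$ on the right and of $\psi_-$ on the left. So $m_+(k)=m_-(k)$, and therefore $m_+\equiv m_-=:m$.

It follows that for every $k\in\mathbb C\setminus D$, the solution $\psi(\cdot,k)$ with Cauchy data $(1,m(k))$ at $x_0$ decays at both ends. Both halves of Lemma 8 apply to it. As $k\to\infty$ in $\mathbb C\setminus D$, we obtain
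$$m(k)/k\to1,\qquad\psi(x,k)e^{-\phi(x,k)}\to1\quad\text{for each }x.\tag{7}$$
In particular $m$ is rational. Write $m=S/P_*$ with coprime real polynomials, where $P_*$ is monic of degree $N$.

*Step 3: the polynomial.* Let $\Psi(\cdot,k)$ solve (4) with Cauchy data $(P_*(k),S(k))$ at $x_0$, and put $P=\Psi e^{-\phi}$. Then $P$ solves (2), is entire in $k$, and is real for real $k$. By (7), $P(x,k)/P_*(k)\to1$ as $k\to\infty$. Liouville's theorem shows that $P(x,\cdot)$ is a monic polynomial of degree $N$. Its coefficients belong to $W^{2,1}_{\rm loc}$ by interpolation in $k$. This proves Theorem 4(a). ∎

We record two consequences. First,
$$m(k)=k-a(x_0)+\frac{P'(x_0,k)}{P(x_0,k)},\tag{8}$$
where the fraction is in lowest terms and vanishes at infinity. Second, comparing powers of $k$ shows that (2) is equivalent to
$$a'=E-V+2p_1',\qquad p_j''=2ap_j'+2p_1'p_j-2p_{j+1}'\quad(1\le j\le N),\tag{9}$$
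with $p_{N+1}=0$. For given $E$ and $V$, this is a closed system for $(a,p_j,p_j')$ whose right side is polynomial in the unknowns. Its solutions are determined by their values at one point.

## 4. Proof of Theorem 4(b)

If $b+V=E$, then $P=1$ solves (2). By Lemma 7, $e^\phi$ is a positive eigenfunction, so $\lambda_0\equiv E$. This is the first assertion for $n=0$.

For $n\ge1$, put $a_0=a$ and $a_j=a_{j-1}-\frac12u_j'$. Then (3) is equivalent to
$$a_0'=E-V-F_1,\qquad a_j'=\tfrac12(F_j-F_{j+1}),\qquad F_j'=2(a_{j-1}-a_j)F_j\quad(1\le j\le n),\tag{10}$$
with $F_1,\dots,F_n>0$ and $F_{n+1}=0$. This is an open Toda chain with velocities $a_0,\dots,a_n$. Its first particle has half the mass of the others and is pushed by the force $E-V$.

Regard (10) as a system in which $a_0$ is also unknown. Positivity of the $F_j$ is preserved, and
$$\Big(a_0^2+2\sum_{j\ge1}a_j^2+\sum_jF_j\Big)'=2(E-V)a_0.$$
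So every solution with positive $F_j$ exists on all of $\mathbb R$.

Let $J$ be the symmetric tridiagonal matrix with diagonal $a_1,\dots,a_n$ and off-diagonal $\frac12\sqrt{F_2},\dots,\frac12\sqrt{F_n}$. Let $P_j$ be the monic characteristic polynomial of $J$ with its first $j$ rows and columns deleted. With $P_n=1$ and $P_{n+1}=0$,
$$P_{j-1}=(k-a_j)P_j-\tfrac14F_{j+1}P_{j+1}\qquad(1\le j\le n).\tag{11}$$

We use the classical spectral theorem for finite Jacobi matrices (see [Mo]). It gives
$$\frac{P_1(k)}{P_0(k)}=\langle e_1,(k-J)^{-1}e_1\rangle=\sum_{j=1}^n\frac{w_j}{k-\kappa_j},\tag{12}$$
where $\kappa_1<\dots<\kappa_n$, $w_j>0$ and $\sum w_j=1$. Conversely, every such sum arises from a Jacobi matrix with positive off-diagonal entries.

**Lemma 9.** *Along a solution of (10),*
$$P_0'=-\tfrac12F_1P_1,\qquad P_0''+2(k-a_0)P_0'+F_1P_0=0.$$

*Proof.* We show by downward induction on $j=n,\dots,0$ that
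$$P_j'=-\tfrac12F_{j+1}P_{j+1},\qquad(F_{j+1}P_{j+1})'=2F_{j+1}\big(P_j-(k-a_j)P_{j+1}\big).\tag{13}$$
Both identities are trivial for $j=n$. Assume them for some $j\ge1$. Differentiating (11) gives
$$P_{j-1}'=-\tfrac12(F_j-F_{j+1})P_j-\tfrac12(k-a_j)F_{j+1}P_{j+1}-\tfrac12F_{j+1}\big(P_j-(k-a_j)P_{j+1}\big)=-\tfrac12F_jP_j.$$
Next, by (10) and (11),
$$(F_jP_j)'=2F_j\big((a_{j-1}-a_j)P_j-\tfrac14F_{j+1}P_{j+1}\big)=2F_j\big(P_{j-1}-(k-a_{j-1})P_j\big).$$
This proves (13) for $j-1$. The lemma is the case $j=0$. ∎

**From (3) to a flat band.** By Lemma 9, $P_0$ solves (2). So $\lambda_\nu\equiv E$ for some $\nu$, and we must show that $\nu=n$.

We have
$$\sum_j\frac{\kappa_j'}{k-\kappa_j}=-\frac{P_0'}{P_0}=\frac{F_1P_1}{2P_0}.$$
By (12), $\kappa_j'=\frac12F_1w_j>0$. Thus $\kappa_j$ maps $\mathbb R$ bijectively onto a non-empty open interval $I_j$.

For real $k$, the number of zeros of $P_0(\cdot,k)e^\phi$ is the number of $j$ with $k\in I_j$. By Lemma 7 this function is an eigenfunction, so that number is $\nu$ for every $k$. Suppose some $I_j$ had a finite endpoint $k_*$. Points of $I_j$ close to $k_*$ would then lie in more of the intervals than $k_*$ does, which is impossible. Hence every $I_j$ equals $\mathbb R$, and $\nu=n$.

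**From a flat band to (3).** Let $\lambda_n\equiv E$, and carry out the construction of Section 3 at a separating point $x_0$. If $N=0$, then (2) says $b+V=E$, and so $n=0$. Assume $N\ge1$.

Let $k=\xi+i\tau\notin D$ with $\tau>0$. Taking imaginary parts in (5) gives
$$\operatorname{Im}m(k)=2\tau\int_{x_0}^\infty(a-\xi)|\psi|^2=2\tau\int_{-\infty}^{x_0}(\xi-a)|\psi|^2.$$
The first integral is non-negative if $\xi\le a(x_0)$, and the second is non-negative if $\xi\ge a(x_0)$. So the real rational function $m$ has non-negative imaginary part in the upper half-plane. Its poles are therefore real and simple, with negative residues. By (8),
$$\frac{P'(x_0,k)}{P(x_0,k)}=-\sum_{j=1}^N\frac{c_j}{k-\kappa_j},\qquad c_j>0,\quad\kappa_1<\dots<\kappa_N.$$

Set $a_0(x_0)=a(x_0)$ and $F_1(x_0)=2\sum c_j$. Choose $J(x_0)$ so that (12) holds with these $\kappa_j$ and with $w_j=c_j/\sum_i c_i$. Solve the system (10) of length $N$ with these data.

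By Lemma 9, the pair $(a_0,P_0)$ gives a solution of (9). By construction it has the same data at $x_0$ as $(a,P)$. Uniqueness gives $a_0=a$ on $\mathbb R$. So (3) has a solution of length $N$. By the first part of the proof $\lambda_N\equiv E$, and hence $N=n$. ∎

## 5. Ends with finite flux

**Proposition 10.** *Suppose that at each end either $b$ is integrable or $|a|\to\infty$, and that $b$ is integrable at one end at least. Then $H(b)$ is purely absolutely continuous.*

*Proof.* Let $a_\pm\in[-\infty,\infty]$ be the limits of $a$. For real $k$, the bottom of the essential spectrum of $h(k)$ is $\Sigma(k)=\min_\pm(k-a_\pm)^2$.

*Step 1: $h(k)$ is purely absolutely continuous on $(\Sigma(k),\infty)$.* This is the standard argument for potentials of bounded variation. Let $\lambda>\Sigma(k)$. At some end, say $+\infty$, the function $w=\lambda-(k-a)^2$ has a positive limit and an integrable derivative.

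For a non-zero real solution of $\psi''=-w\psi$, put $G=\psi'^2+w\psi^2$. For large $x$ we have $|G'|\le|w'|G/w$, so $G$ stays between two positive constants. Integration by parts gives
$$2\int_0^Lw\psi^2=\int_0^LG+O(1).$$
Thus $\int_0^L\psi^2$ is comparable to $L$ for every non-zero solution.

A solution is called subordinate at $+\infty$ if its $L^2(0,L)$ norm is asymptotically negligible compared with that of any independent solution. We have shown that no such solution exists. By Gilbert's theorem [G], the singular part of the spectral measure is carried by the energies at which some solution is subordinate at both ends. This proves Step 1.

*Step 2: no eigenvalue branch below $\Sigma$ is constant.* Suppose that $E<\Sigma(k)$ is an eigenvalue of $h(k)$ for all real $k$ near $k_0$. Then $E>0$. Let $\Omega$ be the complement in $\mathbb C$ of the crosses
$$\alpha+\big(i\mathbb R\cup[-\sqrt E,\sqrt E]\big),$$
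where $\alpha$ runs over the finite limits $a_\pm$. Note that $k_0\in\Omega$.

For $k\in\Omega$, the map $h(k)-E:\mathcal Q\to\mathcal Q^*$ is Fredholm of index zero. To see this, impose a Dirichlet condition at $0$. This changes neither the Fredholm property nor the index, and it decouples the two half-lines.

* At an end where $|a|\to\infty$, the form is coercive up to a compactly supported potential.
* At an end with finite limit, $q_k$ tends to some $\zeta\notin(-\infty,0]$. The same statement then holds after multiplying the form by $e^{-i(\arg\zeta)/2}$.

By the analytic Fredholm theorem, $h(k)-E$ has a non-trivial kernel throughout the component $\Omega_0$ of $\Omega$ containing $k_0$.

Let $\alpha$ be a finite limit nearest to $k_0$. By symmetry assume $\alpha<k_0$, so that $\alpha+\sqrt E<k_0$. Any limit $\alpha'\neq\alpha$ satisfies $\alpha'<\alpha$ or $\alpha'>k_0+\sqrt E$. So we can choose $\xi$ slightly below $\alpha+\sqrt E$ with
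$$0<\xi-\alpha<\sqrt E,\qquad|\xi-\alpha'|>\sqrt E\quad\text{for any limit }\alpha'\ne\alpha.$$
No limit lies in $[\xi,k_0]$, so $\xi+i\varepsilon\in\Omega_0$ for every $\varepsilon>0$.

Let $\psi_\varepsilon$ be an $L^2$-normalized element of the kernel at $k=\xi+i\varepsilon$. Pairing the equation with $\psi_\varepsilon$ gives
$$\|\psi_\varepsilon'\|^2+\|(a-\xi)\psi_\varepsilon\|^2=E+\varepsilon^2,\qquad\int(a-\xi)|\psi_\varepsilon|^2=0.\tag{14}$$
So $\psi_\varepsilon$ is bounded in $\mathcal Q$ as $\varepsilon\to0$. Any weak limit solves $h(\xi)\psi=E\psi$. Since $E>\Sigma(\xi)$, it vanishes by Step 1. Hence $\psi_\varepsilon\to0$ locally uniformly, and by (4) also $\psi_\varepsilon'\to0$ locally uniformly.

At an end with limit $\alpha'\ne\alpha$, we have $\operatorname{Re}q_{\xi+i\varepsilon}\ge c>0$ on a fixed half-line for small $\varepsilon$. By (5), the $L^2$ norm of $\psi_\varepsilon$ on that half-line tends to zero. Therefore, for every $\delta>0$,
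$$\int_{\{|a-\alpha|>\delta\}}|\psi_\varepsilon|^2\to0.$$
Together with the bound on $\|(a-\xi)\psi_\varepsilon\|$ and the Cauchy–Schwarz inequality, this gives
$$\int(a-\xi)|\psi_\varepsilon|^2\to\alpha-\xi\ne0.$$
This contradicts (14).

*Step 3: conclusion.* Let $Z\subset\mathbb R$ be a Borel null set. The eigenvalues below $\Sigma(k)$ are simple and isolated, so they lie on countably many analytic branches defined on open intervals. These branches are non-constant by Step 2. Hence, for almost every $k$, neither these eigenvalues nor $\Sigma(k)$ belong to $Z$. With Step 1, this gives $\mathbf 1_Z(h(k))=0$ for almost every $k$. Thus $\mathbf 1_Z(H(b))=0$. ∎

## 6. Proofs of Theorem 2 and the corollaries

Let $n\ge1$. System (1) and the system of Corollary 5(b) both have the form
$$u''=-M(e^u-F^*),\qquad F_j^*=2\beta(n+1-j).\tag{15}$$
Here $e^u=(e^{u_1},\dots,e^{u_n})$. The matrix $M$ is tridiagonal, with diagonal $(\gamma,2,\dots,2)$ and off-diagonal entries $-1$. For (1), $\gamma=3$ and $\beta=E/(2n+1)$. For Corollary 5(b), $\gamma=1$ and $\beta=B$. In both cases $M$ is positive definite, since
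$$\langle\eta,M\eta\rangle=(\gamma-1)\eta_1^2+\sum_{j<n}(\eta_j-\eta_{j+1})^2+\eta_n^2.$$
The unique equilibrium is $u^*=\log F^*$.

**Lemma 11.**

1. *Every solution of (15) is global and real analytic. The functions $u$, $u'$ and $\int_0^x(e^{u_1}-2n\beta)$ are bounded.*
2. *The component $u_1$ determines $u$.*
3. *If a sequence of translates of $e^{u_1}$ converges to a constant in $L^1(I)$ for a non-empty bounded open interval $I$, then $u\equiv u^*$.*
4. *There are non-constant periodic solutions converging uniformly to $u^*$.*

*Proof.* The energy
$$\mathcal E=\tfrac12\langle u',M^{-1}u'\rangle+\sum_j(e^{u_j}-F_j^*u_j)$$
is conserved. It has compact sublevel sets, and its minimum is attained only at $(u^*,0)$. Together with the identity $e^u-F^*=-M^{-1}u''$, this gives part 1.

For part 2, the $j$-th equation expresses $e^{u_{j+1}}$ in terms of $u_1,\dots,u_j$.

For part 3, compactness lets us pass to a subsequence along which the translates of $u$ converge locally uniformly to a solution $\tilde u$ with the same energy. Then $\tilde u_1$ is constant on $I$. By the recursion used for part 2, so is every $\tilde u_j$. Hence $\tilde u\equiv u^*$. So $u$ has minimal energy, and $u\equiv u^*$.

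For part 4, let $\Delta=\operatorname{diag}F^*$. The squared frequencies of the linearized system are the eigenvalues of $\Delta^{1/2}M\Delta^{1/2}$. This matrix is positive definite and tridiagonal with non-zero off-diagonal entries, so its eigenvalues are positive and simple. Lyapunov's centre theorem [SM, §16] states that a simple frequency of a Hamiltonian equilibrium, of which no other frequency is an integer multiple, generates a family of periodic orbits shrinking to the equilibrium. We apply it to the largest frequency. ∎

**Proof of Theorem 2(a).** The case $n=0$ is clear. For $n\ge1$, Lemma 11 gives the parametrization, boundedness, analyticity, and the statements about constant and periodic members. It also gives
$$a(x)=(E-2n\beta)x+O(1)=\beta x+O(1),$$
so (C) holds. For $V=0$, system (3) is exactly (1) together with $b=E-e^{u_1}$. Theorem 4(b) gives $\lambda_n\equiv E$. ∎

**Proof of Theorem 2(b).** The "if" part follows from (a).

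By the sign hypothesis, at each end either $b$ is integrable or $|a|\to\infty$. If $b$ is integrable at some end, the spectrum is purely absolutely continuous by Proposition 10. The same holds, by Section 2, if $a$ has equal infinite limits.

In the remaining case there is no singular continuous spectrum, and every eigenvalue is positive. After replacing $b$ by $-b$ if necessary, (C) holds and $b\ge0$ on $(R,\infty)$. Any $x_0>R$ with $a(x_0)\ge\sup_{x\le R}a(x)$ is then a separating point. By Theorem 4(b), $\lambda_n\equiv E$ implies $b\in\mathcal T_n(E)$. ∎

**Proof of Corollary 3.** By Lemma 11, a non-constant member of $\pm\mathcal T_n(E)$ satisfies none of the conditions 1–3. So each condition gives purely absolutely continuous spectrum.

If the spectrum is not purely absolutely continuous, we are in the last case of the preceding proof. There $\lambda_0$ is flat only for constant $b$. Hence the lowest band contributes absolutely continuous spectrum. ∎

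**Proof of Corollary 5.** (a) We may assume (C). If $H(b)$ has an eigenvalue, then $a$ is a component of a solution of (9) with $V=0$. This system is autonomous and polynomial, so $a$ is real analytic.

(b) Every point is separating, so the first statement is Theorem 4(b). That theorem also shows that $\lambda_0$ is flat only for constant $V$. The second statement now follows from parts 1 and 3 of Lemma 11. ∎

## 7. Proof of Theorem 6

We look for a solution of (2), with $V=0$, of the form $P=(k-s)^2+r$ with $r>0$. Write $c=s-a$, $v=s'$ and $z=r'$. Comparing powers of $k-s$ shows that (2) holds if $b=E-4v$ and
$$c'=5v-E,\qquad v'=z-2cv,\qquad r'=z,\qquad z'=-2cz-4vr-2v^2.\tag{16}$$
Conversely, given a solution of (16), put $b=E-4v$ and $s=a+c$. Then $s'=v$, and $P$ solves (2).

*Periodic solutions.* System (16) is invariant under
$$(c,v,r,z)(x)\mapsto(-c,v,r,-z)(-x).$$
So a solution with $c=z=0$ at both $x=0$ and $x=T$ extends to a $2T$-periodic solution.

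Substitute $(c,v,z,E)=\varepsilon(\hat c,\hat v,\hat z,\hat E)$. The system becomes
$$\hat c'=5\hat v-\hat E,\quad\hat v'=\hat z-2\varepsilon\hat c\hat v,\quad r'=\varepsilon\hat z,\quad\hat z'=-4\hat vr-2\varepsilon(\hat c\hat z+\hat v^2).$$
Take $(\hat c,\hat v,r,\hat z)(0)=(0,1,1,0)$. For $\varepsilon=0$ the solution is
$$r=1,\qquad\hat v=\cos2x,\qquad\hat z=-2\sin2x,\qquad\hat c=\tfrac52\sin2x-\hat Ex.$$
At $\varepsilon=0$, the map $(T,\hat E)\mapsto(\hat c(T),\hat z(T))$ vanishes at $(\pi/2,0)$, and its Jacobian determinant there is $2\pi$. The implicit function theorem gives a periodic solution for each small $\varepsilon>0$, with $T=\pi/2+O(\varepsilon)$ and $E=O(\varepsilon^2)$. Uniformly on $[-T,T]$,
$$v=\varepsilon\cos2x+O(\varepsilon^2),\qquad r=1+\varepsilon(\cos2x-1)+O(\varepsilon^2).$$

*The sign of $E$.* Let $\langle\cdot\rangle$ denote the mean over a period. The first equation in (16) gives $\langle v\rangle=E/5$. Put
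$$\Gamma=\langle vr\rangle-\langle v\rangle\langle r\rangle=\tfrac12\varepsilon^2+O(\varepsilon^3).$$
Integration by parts gives $\langle cz\rangle=-\langle c'r\rangle=-5\Gamma$. Averaging the last equation in (16) then gives
$$\tfrac45E\langle r\rangle=6\Gamma-2\langle v^2\rangle=2\varepsilon^2+O(\varepsilon^3).$$
Hence $E=\frac52\varepsilon^2+O(\varepsilon^3)>0$.

*Conclusion.* For small $\varepsilon>0$, the field $b=E-4v$ is analytic and periodic, and it changes sign. Its mean is $\bar b=E/5>0$, so (C) holds. Since $r>0$, Lemma 7 shows that $Pe^\phi$ is a strictly positive eigenfunction of $h(k)$ for every real $k$. Therefore $\lambda_0\equiv E=5\bar b$. ∎

## 8. Remaining questions

We have not treated fields for which, at some end, $b$ is not integrable and $|a|$ does not tend to infinity. Such fields change sign infinitely often. We also do not know whether a non-constant field with $V=0$ can have two flat bands.
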